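\documentclass[11pt,a4paper]{article}

\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}{\operatorname{avg}}

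\title{Doubling Subsets of Hilbert Space Embed in Euclidean Space\\ up to an Iterated Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every doubling subset of Hilbert space has an embedding into a Euclidean space that is bi-Lipschitz up to a power of the iterated logarithm of the distance. The target dimension depends only on the doubling constant. For one compact doubling set, such a power is necessary in every finite dimension. This determines the loss in the Lang--Plaut problem up to the value of an exponent. The construction also characterizes the metric spaces that have such Euclidean embeddings. For doubling subsets of Hilbert space and a fixed target dimension, it gives distortion $(\log\log n)^{O(1)}$ for $n$ points and $(\log(1/\varepsilon))^{O(1)}$ for the $(1-\varepsilon)$-snowflake. Both bounds are optimal up to the exponent.
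\end{abstract}

\section{Introduction}

This paper determines how much must be lost when a doubling subset of Hilbert space is mapped into a Euclidean space. The answer is a power of
\[
 \lambda(t):=1+\log(1+|\log t|),
\]
where $t$ is the distance between the two points under consideration.

By Assouad's theorem \cite{Assouad}, the snowflake $(X,d^{1-\varepsilon})$ of a doubling metric space embeds bi-Lipschitzly into a Euclidean space. Naor and Neiman \cite{NN} made the dimension independent of $\varepsilon\leq1/2$. Olson and Robinson \cite{OR} asked for Euclidean embeddings of the original metric that lose only a power of $1+|\log t|$. Fukano \cite{Fukano} constructed them for all almost homogeneous spaces and every exponent greater than $1$. For general doubling spaces a power of the logarithm cannot be avoided, even with a Hilbert target. This follows from Laakso's example \cite{Laakso,LP}.

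Lang and Plaut \cite{LP}, and later Gupta, Krauthgamer and Lee \cite{GKL}, asked whether there is any loss for a doubling set that already lies in Hilbert space. A recent preprint of OpenAI \cite{OpenAI} shows that there is. Its proof uses compactness and gives no rate. In the positive direction, snowflakes of such sets embed almost isometrically in a dimension that grows as $\varepsilon\to0$ \cite{BRS,GK}. In bounded dimension the best result known to us is due to Ryoo \cite{Ryoo}. It gives distortion $O(\varepsilon^{-1/2-\theta})$ for any fixed $\theta>0$.

We improve the bounds of \cite{Fukano,Ryoo} exponentially for doubling subsets of Hilbert space, and we prove lower bounds of the same form. The first theorem says that the characterization proposed by Lang and Plaut becomes true once powers of $\lambda$ are allowed. Its terms are explained in Definition~\ref{def:loglog}.

\begin{theorem}\label{thm:char}
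The following properties of a metric space $X$ are equivalent.
\begin{enumerate}
\item $X$ is log-log homogeneous and has a log-log bi-Lipschitz embedding into a Hilbert space.
\item $X$ has a log-log bi-Lipschitz embedding into $\R^N$ for some $N$.
\end{enumerate}
\end{theorem}

The substance is the next theorem. It applies in particular to doubling sets.

\begin{theorem}\label{thm:quant}
Let $X$ be an $(M,s)$-log-log homogeneous subset of a Hilbert space. There is a map $F:X\to\R^N$ with
\[
 c\,\frac{|x-y|}{\lambda(|x-y|)^\gamma}\leq|F(x)-F(y)|\leq|x-y|\qquad(x,y\in X,\ x\neq y).
\]
Here $N$ and $\gamma$ depend only on $s$, and $c>0$ depends only on $M$ and $s$.
\end{theorem}

\begin{theorem}\label{thm:doubling}
For every $K\geq2$ there are $N,\gamma,C$ such that every $K$-doubling subset $X$ of a Hilbert space has the following properties.
\begin{enumerate}
\item For $n\geq16$, every subset of $X$ with at most $n$ points embeds into $\R^N$ with distortion at most $C(\log\log n)^\gamma$.
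\item For $0<\varepsilon\leq1/5$, the $(1-\varepsilon)$-snowflake of $X$ embeds into $\R^N$ with distortion at most $C(\log(1/\varepsilon))^\gamma$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
There are a compact doubling set $X_*\subseteq\ell_2$ and a constant $c>0$ such that the following hold for every $N\in\N$.
\begin{enumerate}
\item For every $1$-Lipschitz map $F:X_*\to\R^N$ there are distinct, arbitrarily close points $x,y$ with $|F(x)-F(y)|\leq7|x-y|\,\lambda(|x-y|)^{-1/(7N)}$.
\item For $n\geq16$, some subset of $X_*$ with at most $n$ points needs distortion at least $c(\log\log n)^{1/(7N)}$ in $\R^N$.
\item For $0<\varepsilon\leq1/5$, the $(1-\varepsilon)$-snowflake of $X_*$ needs distortion at least $c(\log(1/\varepsilon))^{1/(7N)}$ in $\R^N$.
\end{enumerate}
\end{theorem}

The exponents do not match, and our values of $\gamma$ are very large. We do not know whether $\gamma$ can be made arbitrarily small by increasing $N$.

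As in \cite{Fukano,NN}, we treat finite sets first and work from large scales to small ones. As in \cite{Tao,Ryoo}, new separation is added in directions normal to the current derivative. Each such addition increases the derivative, and these increases normally accumulate. We cancel them by contracting the map wherever the set fails to fill a flat box. Where no contraction is available, the set is flat enough for the added function to vary slowly. An exponential potential of the singular values lets a contraction in one direction pay for an expansion in another.

Section~\ref{sec:prelims} collects notation and four general lemmas. Section~\ref{sec:proof} proves Theorems~\ref{thm:char}--\ref{thm:doubling}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelims}

We write $|\cdot|$ for Hilbert norms and $\norm\cdot$ for operator norms. Balls are open. The distortion of an injective map $F$ is $\Lip(F)\Lip(F^{-1})$. The function $\lambda$ satisfies
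\begin{equation}\label{eq:lambda}
 \lambda(tv)\leq\lambda(t)\lambda(v),\qquad\lambda(v)\leq\max\{v,1/v\}.
\end{equation}

\begin{definition}[cf.\ \cite{OR,Fukano}]\label{def:loglog}
For $0<r\leq R$, an \emph{$(r,R)$-set} is a set whose nonzero distances lie in $[r,R]$. A metric space is \emph{$(M,s)$-log-log homogeneous} if each of its $(r,R)$-sets has at most $M(\lambda(r)R/r)^s$ points. It is \emph{log-log homogeneous} if this holds for some $M,s\geq1$. A map $F:(X,d)\to(X',d')$ is \emph{log-log bi-Lipschitz} if there are $c,C>0$ and $\gamma\geq0$ with
\[
 c\,d(x,y)\lambda(d(x,y))^{-\gamma}\leq d'(F(x),F(y))\leq Cd(x,y)\qquad(x\neq y).
\]
\end{definition}

\begin{remark}\label{rem:doubling}
A space is \emph{$K$-doubling} if each ball is covered by $K$ balls of half the radius. An $(r,R)$-set in such a space has at most $K^3(R/r)^{\log_2K}$ points. So doubling spaces are log-log homogeneous.
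\end{remark}

\begin{lemma}\label{lem:invariance}
A composition of log-log bi-Lipschitz maps is log-log bi-Lipschitz. If $F$ is such a map on $X$, then $X$ is log-log homogeneous exactly when $F(X)$ is.
\end{lemma}
\begin{proof}
Let $t,t'$ be corresponding distances in $X$ and $F(X)$. Then $|\log t-\log t'|\leq C+\gamma\log\lambda(t)$, so $\lambda(t)$ and $\lambda(t')$ are comparable. This proves the first claim. It also shows that both $F$ and $F^{-1}$ change a distance $t$ by a factor at most $C\lambda(t)^\gamma$. By \eqref{eq:lambda}, either map sends an $(r,R)$-set to an $(r/Q,QR)$-set, where $Q:=C(\lambda(r)R/r)^\gamma$. Since $\lambda(r/Q)\leq Q\lambda(r)$, the second claim follows.
\end{proof}

\begin{definition}[cf.\ \cite{LS}]
An \emph{$(n,t,R)$-cover} of a metric space is a cover by $n$ families of sets of diameter at most $R$, such that distinct members of one family are at distance at least $t$.
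\end{definition}

The next proof combines random ball carving with the Lov\'asz local lemma, as in \cite{GKL,NN}. We use the lemma in this form \cite{AS}: finitely many events can be avoided simultaneously if each has probability at most $1/(4D)$ and is independent of all but fewer than $D$ of the others.

\begin{lemma}\label{lem:covers}
Let $s\in\N$ and $n:=2s+3$. Let $p$ be large in terms of $s$, and let $t>0$. Let $(S,d)$ be totally bounded. Suppose that every $(t',R)$-set in $S$ with $t\leq t'\leq p^nt$ has at most $(pR/t')^s$ points. Then $S$ has an $(n,t,p^nt)$-cover.
\end{lemma}
\begin{proof}
Put $R:=p^{n-1}t$ and order a maximal $R$-separated set $P$. Choose independent radii $\varrho_{z,i}$ uniformly in $[R,2R]$ for $z\in P$ and $i\leq n$. The $i$th partition assigns $x$ to the first $z$ with $d(x,z)<\varrho_{z,i}$.

For $x$ in a maximal $t$-separated set, consider the event that for every $i$ some $z$ has $|d(x,z)-\varrho_{z,i}|\leq2t$. It involves only the at most $(6p)^s$ centers within $3R$ of $x$. So its probability is at most $(4(6p)^st/R)^n\leq p^{-(s+1)n}$. At most $(12p^n)^s$ of these events belong to points within $6R$ of $x$. By the local lemma we can avoid them all.

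Then every ball of radius $t$ lies in one cell of some partition. The $i$th family consists of the sets $\{y:B(y,t)\subseteq U\}$, where $U$ is a cell of the $i$th partition.
\end{proof}

\begin{definition}\label{def:potential}
Let $H$ be a Euclidean space of finite dimension at least $N$, and let $A:H\to\R^N$ be linear. Denote its singular values by $\sigma_1\geq\dots\geq\sigma_N$. Choose orthonormal bases $(e_i)$ of $H$ and $(f_i)$ of $\R^N$ with $Ae_i=\sigma_if_i$ for $i\leq N$ and $Ae_i=0$ for $i>N$. For $p\geq1$ put
\[
 \Theta_p(A):=\e^{3p}+2\sum_{i\leq N}\cosh(p\sigma_i),\qquad\Phi_p(A):=p^{-1}\log\Theta_p(A).
\]
Let $d$ be the number of $\sigma_i\geq1$. For $i\leq d$ put $b_i:=\sinh(p\sigma_i)/\Theta_p(A)$, so that $1\geq b_1\geq\dots\geq b_d>0$. For linear $B:H\to\R^N$ put
\[
 \mathcal L(B):=\sum_{i\leq d}b_i\ip{Be_i,f_i},\qquad
 \mathcal Q(B):=\sum_{i\leq d}b_i\bigl(|Be_i|^2+|B^*f_i|^2\bigr).
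\]
\end{definition}

\begin{lemma}\label{lem:potential}
Let $p,p'$ be large in terms of $N$.
\begin{enumerate}
\item We have $\norm A\leq\Phi_p(A)$ and $\Phi_p(0)\leq4$. Also $|\Phi_p-\Phi_{p'}|\leq|1/p-1/p'|\log(2N+1)$.
\item The function $\Phi_p$ is $1$-Lipschitz for the operator norm and has convex sublevel sets. If $\norm T\leq1$ then $\Phi_p(TA)\leq\Phi_p(A)$.
\item If $\norm B\leq1/p$ then $\Phi_p(A+B)\leq\Phi_p(A)+2\mathcal L(B)+2p\mathcal Q(B)+\e^{-p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $\exp\Phi_p(A)$ is the $\ell_p$ norm of $(\e^3,\e^{\pm\sigma_1},\dots,\e^{\pm\sigma_N})$. This gives (i). Each $\sigma_i$ is $1$-Lipschitz and satisfies $\sigma_i(TA)\leq\sigma_i(A)$. The power series of $\cosh$ shows that $\Theta_p$ is a constant plus a positive combination of even powers of Schatten norms, so it is convex. This gives (ii).

For (iii) let $\hat A:=\left(\begin{smallmatrix}0&A^*\\A&0\end{smallmatrix}\right)$. Then $\Theta_p(A)-\tr\e^{p\hat A}$ does not depend on $A$. The Golden--Thompson inequality states that $\tr\e^{S+T}\leq\tr(\e^S\e^T)$ for symmetric $S,T$ \cite[Section~IX.3]{Bhatia}. Together with $\e^{p\hat B}\leq I+p\hat B+p^2\hat B^2$, it bounds $\Theta_p(A+B)-\Theta_p(A)$ by
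\[
 \sum_{i\leq N}\Bigl(2p\sinh(p\sigma_i)\ip{Be_i,f_i}+p^2\cosh(p\sigma_i)\bigl(|Be_i|^2+|B^*f_i|^2\bigr)\Bigr)+p^2\sum_{i>N}|Be_i|^2.
\]
The terms with $i>d$ total at most $5N\e^p$. For $i\leq d$ we have $\cosh(p\sigma_i)\leq2\sinh(p\sigma_i)$. Divide by $\Theta_p(A)\geq\e^{3p}$ and use $\log x\leq x-1$.
\end{proof}

The last general lemma lowers the rank of a derivative near a small set without increasing $\Phi_p$. It is related in spirit to the tangent fields of \cite{DES}.

\begin{lemma}\label{lem:contraction}
Let $k\leq N$ and $p\geq1$. Let $Y\subseteq\R^N$ have at most $m$ points. There is a smooth $1$-Lipschitz map $\tau:\R^N\to\R^N$ with
\[
 \sup_z|\tau(z)-z|+\Lip(D\tau)\leq C_N\,p\,m^{1/k},\qquad
 \sigma_k(D\tau(z))\leq\e^{-2p}\quad\text{if }\dist(z,Y)\leq1.
\]
\end{lemma}
\begin{proof}
Put $R:=m^{1/k}$. Constants depend only on $N$. First take distinct points $y_1,\dots,y_l\in\R^k$ with $l\leq m$, and a cube $Q\subseteq\R^k$ of volume $l$ centered at $0$. By the existence theorem for semidiscrete transport \cite{AHA}, there is a function $g(z)=\max_i(\ip{z,y_i}-c_i)$ such that each index $i$ attains the maximum on a subset $Q_i\subseteq Q$ of volume $1$. The convex function $\phi_0(y):=\max_{z\in Q}(\ip{z,y}-g(z))$ is $CR$-Lipschitz. Its subdifferential at $y_i$ contains $Q_i$, and hence two points $z,z'$ with $|z-z'|\geq1$.

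Let $\beta_t$ be the Gaussian density with covariance $tI$. Integration by parts and convexity give
\begin{align*}
 \Delta(\phi_0*\beta_1)(y_i)&=\int\ip{\nabla\phi_0(y_i+v),v}\beta_1(v)\,dv\\
 &\geq\int(\phi_0(y_i+v)-\phi_0(y_i))\beta_1(v)\,dv\geq\frac12\int|\ip{z-z',v}|\beta_1(v)\,dv\geq c.
\end{align*}
The measure $\Delta\phi_0$ is positive, and $\beta_2(v+h)\geq c\beta_1(v)$ for $|h|\leq1$. So $\phi_0*\beta_2$ has Laplacian at least $c$ within distance $1$ of each $y_i$.

For each coordinate projection $P_I:\R^N\to\R^k$ let $\phi_I$ be this smooth convex function for the set $P_IY$. Put $\phi:=\sum_I\phi_I\circ P_I$. Its derivatives of orders one, two and three are bounded by some $C_1R$. Let $V$ be a $k$-dimensional subspace. By the Cauchy--Binet formula some $P_I|_V$ has determinant at least $\binom Nk^{-1/2}$ in absolute value, and so all its singular values are at least this large. Hence the trace of $D^2\phi$ on $V$ is at least $c$ within distance $1$ of $Y$. At such points the $k$ smallest eigenvalues of $D^2\phi$ have sum at least $c$.

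The map $\tau_1(z):=z-\nabla\phi(z)/(C_1R)$ moves points by at most $1$. It satisfies $0\leq D\tau_1\leq I$ and $\Lip(D\tau_1)\leq1$. Within distance $1$ of $Y$ we have $\sigma_1\cdots\sigma_k(D\tau_1)\leq\e^{-c/R}$. Repeat the construction for $\tau_1(Y)$, and continue for $\lceil2kpR/c\rceil$ steps. The product $\sigma_1\cdots\sigma_k$ is submultiplicative. The displacements and the Lipschitz constants of the derivatives add. So the composition has the stated properties.
\end{proof}

\section{Euclidean embeddings}\label{sec:proof}

One step of the construction separates all pairs in a window of about $p$ dyadic scales. It loses a power of $p$ in the lower bound and increases $\Phi_p$ by only $O(\e^{-p})$. Thus about $\e^p$ steps can be afforded.

\subsection{Scales}

Fix $s\in\N$ and put $k:=2s$ and $c_0:=9s+21$. Until Section~\ref{sec:general}, the letters $c,C$ and the notation $O(\cdot)$ refer to constants that depend only on $s$, unless we say otherwise. The integer $p$ is at least a large constant $p_0=p_0(s)$. The space $H$ is as in Definition~\ref{def:potential}. No estimate depends on its dimension.

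\begin{definition}
The \emph{window} of a pair $(r,p)$ is the interval $[\e^pr,\e^{2p}r]$. A set $X\subseteq H$ is \emph{$p$-regular at scale $r$} if every $(t,R)$-set in $X$ with $\e^{-p^2}r\leq t\leq\e^{p^2}r$ has at most $(pR/t)^s$ points.
\end{definition}

\subsection{Superposition of scales}

We shall need to place functions of many scales in a fixed number of coordinates, for a metric that has good covers but need not be doubling. The random choice in \cite{Fukano} requires a packing bound, so we use a deterministic procedure. See \cite{David} for a related problem for snowflakes.

In this subsection $(Z,\rho)$ is a metric space, $\R^n$ has the maximum norm, and constants depend only on $n$. The number $\eta>0$ is small in terms of $n$, and $\mu_0:=\eta^{7\cdot3^{n^2}}$.

\begin{lemma}\label{lem:restore}
There is $c=c(n)\in\N$ with the following property. Let $r>0$, and suppose that $Z$ has an $(n,t,t/\eta)$-cover for every $t\in[\eta^cr,r]$. Let $u:Z\to\R^n$ be $L$-Lipschitz with $L\leq2$. Suppose that on each ball of radius $r$ some coordinate of $u$ is $\mu_0$-Lipschitz. Then there is an $(L+c\eta)$-Lipschitz map $u'$ within $\mu_0r$ of $u$ such that on each ball of radius $\eta^cr$ some coordinate of $u'$ is constant.
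\end{lemma}
\begin{proof}
Put $J:=n(n-1)$. For $0\leq j\leq J$ put
\[
 \mu_j:=\mu_0^{3^{-j}}\leq\eta^7,\qquad r_j:=(\eta\mu_0)^{2j}r,\qquad\delta_j:=\eta\mu_0r_j.
\]
Call the numbers $\delta_j$ and $\sqrt{\mu_j}\,\delta_j$ \emph{meshes}. We modify $u$ in stages $j=0,\dots,J$. Stage $j$ changes $u$ by at most $\delta_j$ and raises its Lipschitz constant by $O(\eta)$, so that constant stays below $3$. At stage $j$ a coordinate is \emph{slow at $x$} if it is $\mu_j$-Lipschitz on $B(x,r_j)$.

The stages $j<J$ run through the ordered pairs $(g,f)$ of distinct coordinates. Write $\mu=\mu_j$ and $\delta=\delta_j$. Define continuous functions $P,S:\R\to\R$ by
\[
 P=l\delta\ \text{ on }[(l-2\eta)\delta,(l+2\eta)\delta],\qquad
 S=(l+\tfrac12)\delta\ \text{ on }[(l+\eta)\delta,(l+1-\eta)\delta]\qquad(l\in\Z)
\]
and by affine interpolation elsewhere. Then $\Lip(P)\leq1+5\eta$ and $\Lip(S)\leq1/(2\eta)$. Put
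\[
 v:=f+g/\sqrt\mu,\qquad\tilde f:=P(v)-g/\sqrt\mu,\qquad\tilde g:=\sqrt\mu\,(S(v)-S(f)).
\]
We have $|\tilde f-f|\leq2\eta\delta$ and $|\tilde g-g|\leq\sqrt\mu\,\delta$. Let $\Sigma$ be the set where $g$ is slow, and put $\chi:=\min\{1,(2-4\rho(\cdot,\Sigma)/r_j)_+\}$. Replace $f$ by $f+\chi(\tilde f-f)$ and $g$ by $g+\chi(\tilde g-g)$. Every coordinate then satisfies
\begin{equation}\label{eq:stage}
 |u_i^{\rm new}(x)-u_i^{\rm new}(x')|\leq(1+5\eta)|u_i(x)-u_i(x')|+5\eta^{-1}\sqrt\mu\,\rho(x,x').
\end{equation}
This is clear if $\rho:=\rho(x,x')\geq r_j/2$ or $\chi(x)=\chi(x')=0$. Otherwise $|g(x)-g(x')|\leq\mu\rho$. In that case the increment of $\tilde f$ is at most $(1+5\eta)|f(x)-f(x')|+3\sqrt\mu\rho$ and that of $\tilde g$ is at most $4\eta^{-1}\sqrt\mu\rho$. The variation of $\chi$ contributes at most $\mu\rho$. This proves \eqref{eq:stage}.

Since $\mu\leq\eta^7$, inequality \eqref{eq:stage} shows that a coordinate which is slow at a point remains slow there at the next stage. At a point $x\in\Sigma$ there are three cases.
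\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\dist(f(x),\delta\Z)\leq\eta\delta$, then the new $f(x)$ is within $3\eta\delta$ of $\delta\Z$.
\item If $\dist(v(x),\delta\Z)\leq\eta\delta$, then $P(v)$ is constant on $B(x,r_{j+1})$. So the new $f$ is slow at $x$.
\item Otherwise the new $g(x)$ lies in $\sqrt\mu\,\delta\Z$.
\end{enumerate}
Every point starts with a slow coordinate. So after these stages, at each point either (a) or (c) has occurred, or all coordinates are slow.

At stage $J$ take an $(n,t,\delta_J)$-cover with $t:=\eta\delta_J$. Let $U$ be a member of the $i$th family that contains a point where $u_i$ is slow. There is $v_U\in\sqrt{\mu_J}\,\delta_J\Z$ with $|v_U-u_i|\leq\sqrt{\mu_J}\,\delta_J$ on the $t/2$-neighborhood of $U$. Add $(1-2\rho(\cdot,U)/t)_+(v_U-u_i)$ to $u_i$. These functions are $\eta$-Lipschitz, and for fixed $i$ at most one is nonzero at any point. Now $u_i=v_U$ on $U$.

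The changes after stage $j$ total at most $\eta\sqrt{\mu_j}\,\delta_j$. Hence for every $x$ there are $i$ and a mesh $\delta'$ with $\dist(u_i(x),\delta'\Z)\leq4\eta\delta'$. Let $W\subseteq\R$ be the union of the $5\eta\delta'$-neighborhoods of $\delta'\Z$ over all meshes. It has density $O(\eta)$ in each interval $[l\delta_0,(l+1)\delta_0]$. So there is a nondecreasing $(1+O(\eta))$-Lipschitz function that fixes $\delta_0\Z$ and is constant on each component of $W$. Compose every coordinate with this function. The total change is at most $3\delta_0\leq\mu_0r$, and $u_i$ becomes constant on $B(x,\eta\delta'/3)$.
\end{proof}

\begin{lemma}\label{lem:superpose}
There is $c_1=c_1(n)\in\N$ with the following property. Let $t_1,\dots,t_J>0$ satisfy $t_{j+1}\leq\eta^{c_1}t_j$, with $J\leq\eta^{-1/2}$. Suppose that $Z$ has an $(n,t,t/\eta)$-cover for every $t\in[\eta^{c_1}t_J,t_1]$. Let $\psi_j:Z\to[0,t_j]$ be $1$-Lipschitz. Then there is a $1$-Lipschitz map $u:Z\to[-t_1,t_1]^n$ such that
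\[
 \norm{u(x)-u(x')}_\infty\geq\eta^{c_1}t_j\quad\text{whenever }\rho(x,x')<t_j\text{ and }|\psi_j(x)-\psi_j(x')|\geq\eta t_j.
\]
\end{lemma}
\begin{proof}
Put $c_1:=c(n)+7\cdot3^{n^2}+2$ and start with $u=0$. Before step $j$, some coordinate of $u$ is constant on each ball of radius $t_j$. Add $\mu_0\psi_j$ to all coordinates. This separates the pairs in question by $\mu_0\eta t_j$. Lemma~\ref{lem:restore} with $r=\eta^2t_j$ then restores the hypothesis for step $j+1$. That modification and all later steps change $u$ by at most $2\mu_0\eta^2t_j$. The final Lipschitz constant is at most $J(\mu_0+c(n)\eta)\leq1$.
\end{proof}

\subsection{Separation in one window}

From now on we use the values
\begin{gather*}
 n:=12s+6,\qquad a:=6s+6,\qquad b:=3s(a+2)+2,\qquad\eta:=p^{-(a+b+3)},\\
 c_2:=(a+b+3)c_1(n),\qquad N_0:=k+2n^2c_2,\qquad\gamma:=c_2+5.
\end{gather*}

\begin{proposition}\label{prop:window}
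Let $X\subseteq H$ be finite, nonempty and $p$-regular at scale $1$, with $\diam X\leq\e^{7p}$. Let $A:H\to\R^{N_0}$ be linear with $\sigma_k(A)\leq2\e^{-p}$. There is a $C^1$ map $w:H\to\R^{N_0}$ with the following properties.
\begin{enumerate}
\item $|w|\leq\e^{3p}$, $\norm{Dw}\leq1/p$ and $\Lip(Dw)\leq\e^{8sp}$.
\item $\Phi_p(A+Dw(x))\leq\Phi_p(A)+2\e^{-p}$ for $x\in X$.
\item $|A(x-x')+w(x)-w(x')|\geq p^{-\gamma}|x-x'|$ for $x,x'\in X$ with $\e^p\leq|x-x'|\leq\e^{2p}$.
\end{enumerate}
\end{proposition}

The proof occupies this subsection. We use the notation of Definition~\ref{def:potential} for $A$. Note that $d<k$. Let $E$ be the span of $e_1,\dots,e_d$, and write $\partial_i$ for the derivative along $e_i$. Let $Y$ be a maximal $1/2$-separated subset of $X$, and let $V$ be the span of $E\cup Y$. Then $\dim V\leq k+(2p\e^{7p})^s$. Put
\[
 Z:=\{x\in V:\dist(x,Y)\leq1\},\qquad\theta_m:=2^{m-p}\quad(0\leq m\leq p).
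\]
A $(t,R)$-set in $Z$ with $4\leq t\leq\e^{3p}$ has at most $(4pR/t)^s$ points. ``Almost everywhere'' refers to Lebesgue measure on $V$.

\begin{definition}\label{def:gain}
Let $0\leq m\leq p$, and let $r\in[1,\e^{3p}]$ be a power of $2$. Let $d_m$ be the number of $b_i\geq\theta_m^2$. For $i\leq d_m$ put $\ell_i:=r\sqrt{b_i}/\theta_m$, and let $\Gamma_i$ be the measure with density $(2\ell_i)^{-1}\e^{-|t|/\ell_i}$ on the line $\R e_i$. Define functions on $V$ by
\[
 \omega:=\min\{1,\dist(\cdot,Z)/r\},\qquad h_0:=\omega^2,\qquad h_i:=\Gamma_i*h_{i-1},\qquad G_{r,m}:=\theta_m^2\sum_{i=1}^{d_m}h_i.
\]
The \emph{gain} $G$ is the sum of these $O(p^2)$ functions $G_{r,m}$.
\end{definition}

The gain is small at $x$ only if long boxes through $x$ stay close to $Z$. The next lemma converts gain into a decrease of the potential. It is a vector field form of the one-dimensional Hardy inequality, applied one coordinate at a time.

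\begin{lemma}\label{lem:hardy}
There is a $Cp^2$-Lipschitz map $\xi:V\to\operatorname{span}(f_1,\dots,f_d)$ with $|\xi|\leq Cp^2\e^{3p}$ such that, almost everywhere on $Z$,
\[
 \mathcal L(D\xi)\leq-2^{-k}G,\qquad\mathcal Q(D\xi)\leq Cp^2G.
\]
\end{lemma}
\begin{proof}
Fix $r,m$ and write $\theta=\theta_m$. Let $\kappa_i$ be the measure $\Gamma_i$ multiplied by the sign of $t$, and put $\zeta_i:=\kappa_i*h_{i-1}$. Then $|\zeta_i|\leq h_i\leq1$, and almost everywhere
\[
 \ell_i\partial_i\zeta_i=h_{i-1}-h_i,\qquad|\partial_j\zeta_i|\leq h_i/\ell_j\quad(j<i),\qquad|\nabla\zeta_i|\leq2\sqrt{h_i}/r.
\]
The first two relations follow by differentiating the kernels. The third follows from $|\nabla h_0|\leq2\omega/r$ and the Cauchy--Schwarz inequality. Put
\[
 \xi_i:=2^{-i}r\theta b_i^{-1/2}\zeta_i,\qquad\xi_{r,m}:=\sum_{i\leq d_m}\xi_if_i.
\]
This map is $2$-Lipschitz and bounded by $r$. On $Z$ we have $h_0=0$, so
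\[
 \mathcal L(D\xi_{r,m})=\theta^2\sum_{i\leq d_m}2^{-i}(h_{i-1}-h_i)\leq-2^{-k}G_{r,m}.
\]
Next, $b_i|\nabla\xi_i|^2\leq4\theta^2h_i$. This also bounds $b_j(\partial_j\xi_i)^2$ for $i\leq j\leq d$. For $j<i$ we have $b_j(\partial_j\xi_i)^2\leq\theta^4h_i^2/b_i\leq\theta^2h_i$. Hence $\mathcal Q(D\xi_{r,m})\leq CG_{r,m}$. Let $\xi$ be the sum of all $\xi_{r,m}$, and apply the Cauchy--Schwarz inequality to the quadratic form $\mathcal Q$.
\end{proof}

\begin{definition}\label{def:rho}
Put $S_m:=\{x\in Z:G(x)\leq\e^{-k}\theta_m^2/4\}$ for $0\leq m<p$, and put $S_p:=Z$. For $v=v^\perp+\sum_{i\leq d}v_ie_i\in V$ with $v^\perp\perp E$ put
\[
 |v|_m^2:=|v^\perp|^2+\sum_{i\leq d}\min\{1,\theta_m^2/b_i\}\,v_i^2.
\]
The sets $S_m$ and the norms $|\cdot|_m$ increase with $m$, and $|\cdot|_p=|\cdot|$. Allow a step between two points $x,x'$ of any $S_m$ at cost $|x-x'|_m$. Let $\rho(x,x')$ be the infimum of the total costs of finite chains of such steps from $x$ to $x'$. It is a metric on $Z$ with $|x-x'|_0\leq\rho(x,x')\leq|x-x'|$.
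\end{definition}

The gain will pay for any function that is Lipschitz for $\rho$. We now show that there are enough such functions.

\begin{lemma}\label{lem:packing}
For $\e^{p/2}\leq t\leq\e^{3p}$, a $(t,R)$-set in $(S_m,|\cdot|_m)$ has at most $(pR/t)^{3s}$ points.
\end{lemma}
\begin{proof}
If $m=p$ or $d_m=0$, the norm is Euclidean and we use the bound for $Z$. Otherwise take a power of two $r\in[t/(20k),t/(10k)]$ in Definition~\ref{def:gain}. Tile $E':=\operatorname{span}(e_1,\dots,e_{d_m})$ by boxes with sides $\ell_i$. Each side has length $r$ for $|\cdot|_m$. So the projection of our set to $E'$ meets at most $(CR/t)^k$ boxes.

Let $y_j+z_j$, $1\leq j\leq J$, be the points over one box, where $y_j\in E'$ and $z_j\perp E'$. The $z_j$ form a Euclidean $(t/2,R)$-set. Let $\Gamma$ be the density of $\Gamma_1*\dots*\Gamma_{d_m}$ on $E'$. Since $\Gamma(y_1-y)\leq\e^k\Gamma(y_j-y)$, the definition of $S_m$ gives
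\[
 \int_{E'}\Gamma(y_1-y)\sum_j\omega(y+z_j)^2\,dy\leq\e^k\sum_jh_{d_m}(y_j+z_j)\leq J/4.
\]
So for some $y$ at least $J/2$ of the points $y+z_j$ are within $r$ of $Z$. They give a $(t/4,2R)$-set in $Z$. Hence $J\leq2(32pR/t)^s$. Since $k=2s$ and $p$ is large, the claim follows.
\end{proof}

\begin{lemma}\label{lem:rhocovers}
The space $(Z,\rho)$ has the following properties.
\begin{enumerate}
\item It has an $(n,t,p^at)$-cover for every $t\in[\e^{p/2},\e^{5p/2}]$.
\item For every $R\in[\e^p,p^2\e^{2p}]$ there are $2n$ functions $\psi:Z\to[0,R]$ that are $1$-Lipschitz for $\rho$ and satisfy the following. If $\rho(x,x')\geq2R/p^2$ and $|x-x'|\leq R$, then one of them has $|\psi(x)-\psi(x')|\geq\eta R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The \emph{level} of $x$ is the least $m$ with $\rho(x,S_m)<(m+1)t$. Points whose levels differ by at least $2$ are more than $t$ apart. Let $x$ have level $m$. Follow a chain from $x$ to $S_m$ of cost less than $(m+1)t$, and let $\pi(x)$ be its first point in $S_m$. The steps before that point use norms of index greater than $m$. Hence
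\begin{equation}\label{eq:pi}
 \rho(x,\pi(x))<(p+1)t,\qquad|x-\pi(x)|_m<(p+1)t.
\end{equation}
If $m\geq1$, a chain from $x$ of cost less than $t$ avoids $S_{m-1}$. So in all cases
\begin{equation}\label{eq:near}
 \rho(x,x')<t\quad\Longrightarrow\quad|x-x'|_m<t.
\end{equation}

By Lemmas~\ref{lem:covers} and~\ref{lem:packing}, the space $(S_m,|\cdot|_m)$ has an $(n/2,p^2t,p^{a-1}t)$-cover. Pull it back by $\pi$ to the points of level $m$. By \eqref{eq:pi} the resulting sets have $\rho$-diameter at most $p^at$. By \eqref{eq:pi} and \eqref{eq:near}, two of them from one family are at $\rho$-distance at least $t$. Merge corresponding families over the even levels, and likewise over the odd levels.

(ii) Use this cover with $t:=p^{-a-2}R$. Say that two members of one family \emph{conflict} if their $t$-neighborhoods for $\rho$ contain points at Euclidean distance at most $R$. Fix a member $U$ of level $m$. Choose a point in $U$ and in each member of level $m$ that conflicts with $U$. By \eqref{eq:pi} and \eqref{eq:near}, their images under $\pi$ form a $(p^2t,p^{a+3}t)$-set in $(S_m,|\cdot|_m)$. It has at most $p^{3s(a+2)}$ points. Color greedily, with separate colors for each level. This gives labels $\nu_U\in p^{-b}\{1,\dots,p^b\}$ that differ on conflicting members.

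For each family take the two functions
\[
 \psi^0:=\sum_U(t/2-\rho(\cdot,U))_+,\qquad\psi^1:=\sum_U\nu_U(t/2-\rho(\cdot,U))_+.
\]
At most one term is nonzero at any point. So the sums are maxima, and they are $1$-Lipschitz. Given $x,x'$ as in (ii), use a family with a member $U\ni x$. Then $\rho(x',U)\geq t$. Hence $\psi^1(x')=\nu'\psi^0(x')$, where $\nu'$ is $0$ or the label of a member that conflicts with $U$. The function $\psi^1-\nu'\psi^0$ vanishes at $x'$ and has absolute value at least $p^{-b}t/2$ at $x$. So $\psi^0$ or $\psi^1$ changes by at least $p^{-b}t/4\geq\eta R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Take the functions of Lemma~\ref{lem:rhocovers}(ii) for all powers $R=p^j$ in $[\e^p,p^2\e^{2p}]$. There are at most $p$ such powers. Apply Lemma~\ref{lem:superpose} once for each of the $2n$ indices and each residue class of $j$ modulo $c_2$. We obtain a map $u$ with $2n^2c_2$ coordinates, each $1$-Lipschitz for $\rho$ and bounded by $p^2\e^{2p}$. Choosing $R\in[2|x-x'|,2p|x-x'|)$ shows that
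\begin{equation}\label{eq:usep}
 |u(x)-u(x')|\geq p^{-c_2}|x-x'|\quad\text{if }\e^p/2\leq|x-x'|\leq\e^{2p}\text{ and }\rho(x,x')\geq|x-x'|/4.
\end{equation}
Extend each coordinate to a Euclidean $1$-Lipschitz function on $V$ with the same bound. Regard $u$ as a map into $\operatorname{span}(f_{k+1},\dots,f_{N_0})$.

On $S_m$ each coordinate of $u$ is $1$-Lipschitz for $|\cdot|_m$. At a density point of $S_m$ where $u$ is differentiable, this gives $b_i|\partial_iu|^2\leq C\theta_m^2$. Use the least $m$ with $x\in S_m$, and note that $(Du)^*f_i=0$ for $i\leq d$. It follows that $\mathcal Q(Du)\leq C(G+4^{-p})$ almost everywhere on $Z$.

Put $w_0:=p^{-4}(\xi+u)$. Then $|w_0|\leq\e^{3p}$ and $\Lip(w_0)\leq1/p$. By Lemma~\ref{lem:hardy}, almost everywhere on $Z$,
\begin{equation}\label{eq:balance}
 \mathcal L(Dw_0)+p\mathcal Q(Dw_0)\leq-2^{-k}p^{-4}G+Cp^{-5}G+Cp^{-7}4^{-p}\leq\e^{-p}/2.
\end{equation}
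For $x\in H$ let $\bar x$ be its orthogonal projection to $V$. Let $w(x)$ be the mean of $w_0$ over the ball $B_V(\bar x,1/2)$. The ratio of surface area to volume of this ball is $2\dim V$. So $\Lip(Dw)\leq2\dim V/p$, and (i) holds. For $x\in X$ the ball lies in $Z$. Since $\mathcal L+p\mathcal Q$ is convex, (ii) follows from \eqref{eq:balance} and Lemma~\ref{lem:potential}(iii).

For (iii) put $v:=x-x'$. If the component of $v$ in $E$ has length at least $|v|/2$, then $|Av|\geq|v|/2$ and we use $\Lip(w)\leq1/p$. Otherwise $\rho(\bar x,\bar x')\geq|v|/2-1$, because the projection moves points of $X$ by at most $1/2$. So \eqref{eq:usep} applies to $\bar x,\bar x'$. The component of $Av+w(x)-w(x')$ in $\operatorname{span}(f_{k+1},\dots,f_{N_0})$ then has length at least
\[
 \tfrac12p^{-c_2-4}|v|-2\e^{-p}|v|-1\geq p^{-\gamma}|v|.\qedhere
\]
\end{proof}

\subsection{Uniform estimates}

We next pass from linear maps to maps with a slowly varying derivative. Put $n_0:=2s+3$.

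\begin{lemma}\label{lem:patch}
Let $X\subseteq H$ be finite and $p$-regular at scale $1$, and let $1\leq\ell\leq\e^{19p}$. Let $\mathcal U$ be part of one family of an $(n_0,\ell,p^{n_0}\ell)$-cover of $X$. Let $F:H\to\R^{N_0}$ be $C^1$ with $\Lip(DF)\leq\e^{-2p}/\ell$. For $U\in\mathcal U$ choose $x_U\in U$, and put $A_U:=DF(x_U)$ and $U^*:=\{x\in X:\dist(x,U)\leq\ell/4\}$. Let $\kappa\geq\e^p/\ell$. Suppose that $C^1$ maps $w_U$ on $H$ satisfy
\[
 |w_U|\leq\e^{-2p}\ell,\quad\norm{Dw_U}\leq20,\quad\Lip(Dw_U)\leq\kappa,\quad
 \Phi_p(A_U+Dw_U)\leq\Phi_p(A_U)+2\e^{-p}\text{ on }U^*.
\]
Then there is a $C^1$ map $F'$ with
\[
 |F'-F|\leq\e^{-2p}\ell,\quad\Lip(F'-F)\leq21,\quad\Lip(DF')\leq2\kappa,\quad
 \Phi_p(DF')\leq\Phi_p(DF)+4\e^{-p}\text{ on }X.
\]
Moreover $\norm{DF'-A_U-Dw_U}\leq\e^{-p}$ on the $\ell/10$-neighborhood of $U$ in $H$.
\end{lemma}
\begin{proof}
Let $\beta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/5]$ and to $0$ on $[1/4,\infty)$. Put $\chi_U(x):=1-\prod_y(1-\beta(|x-y|/\ell))$, where $y$ runs through a maximal $\ell/10$-separated subset of $U$. There are $p^{O(1)}$ factors. So $|\nabla\chi_U|\leq p^{O(1)}/\ell$ and $\norm{D^2\chi_U}\leq p^{O(1)}/\ell^2$. The supports are disjoint, and $\chi_U=1$ on the $\ell/10$-neighborhood of $U$.

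Put $F':=F+\sum_U\chi_Uw_U$. On the support of $\chi_U$, both $DF-A_U$ and $DF'-A_U-\chi_UDw_U$ have norm at most $p^{O(1)}\e^{-2p}\leq\e^{-p}$. The bound for $\Phi_p$ follows from Lemma~\ref{lem:potential}(ii). The other bounds follow from the product rule.
\end{proof}

\begin{lemma}\label{lem:step}
Let $X\subseteq H$ be finite and $p$-regular at scale $r$. Then $X$ is a union of $n_0^2$ sets $X_\alpha$ with the following property. Let $F:H\to\R^{N_0}$ be $C^1$ with $\Lip(DF)\leq\e^{-c_0p}/r$ and with $\norm{DF}\leq10$ on $X$. For each $\alpha$ there is a $C^1$ map $F''$ such that
\begin{enumerate}
\item $|F''-F|\leq\e^{c_0p}r$, $\Lip(F''-F)\leq42$ and $\Lip(DF'')\leq\e^{c_0p}/r$;
\item $\Phi_p(DF'')\leq\Phi_p(DF)+8\e^{-p}$ on $X$;
\item $|F''(x)-F''(x')|\geq\frac12p^{-\gamma}|x-x'|$ if $x\in X_\alpha$, $x'\in X$ and $|x-x'|$ lies in the window of $(r,p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
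Rescale so that $r=1$. Lemma~\ref{lem:covers} gives an $(n_0,\ell,p^{n_0}\ell)$-cover of $X$ for $\ell=\e^{19p}$ and another for $\ell=\e^{6p}$. Let $\alpha=(\mathcal U_1,\mathcal U_2)$ consist of one family from each. Let $X_\alpha$ be the set of points covered by both.

We first use Lemma~\ref{lem:patch} for $\mathcal U_1$, with $\kappa=\e^{-9p}$. Put $t:=\e^{13p}$. A maximal $t/10$-separated subset of $U^*$ has $m\leq p^{O(1)}\e^{6sp}$ points, so $m^{1/k}\leq p^{O(1)}\e^{3p}$. Apply Lemma~\ref{lem:contraction} to its image under $A_U/t$, and put
\[
 w_U(x):=t\,\tau(A_Ux/t)-A_Ux.
\]
Then $|w_U|\leq\e^{17p}$, $\norm{Dw_U}\leq20$ and $\Lip(Dw_U)\leq\e^{-9p}$. Also $A_U+Dw_U=D\tau\cdot A_U$, so $\Phi_p$ does not increase. The resulting map $F'$ has $\Lip(DF')\leq\e^{-8p}$, and $\sigma_k(DF')\leq2\e^{-p}$ on $X_\alpha$.

Now use Lemma~\ref{lem:patch} for $F'$ and the members of $\mathcal U_2$ that meet $X_\alpha$, with $x_U\in X_\alpha$ and $\kappa=\e^{8sp}$. Take $w_U$ from Proposition~\ref{prop:window} applied to $U^*$ and $A_U$. The resulting map $F''$ satisfies (i) and (ii). For a pair as in (iii), the segment $[x,x']$ lies in the $\e^{6p}/10$-neighborhood of the member containing $x$. So $|F''(x)-F''(x')|\geq(p^{-\gamma}-\e^{-p})|x-x'|$.
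\end{proof}

\subsection{Finite subspaces}

\begin{proposition}\label{prop:finite}
Let $X\subseteq H$ be finite and $p_j$-regular at scale $r_j$ for $j=1,\dots,J$, with integers $p_j\geq p_0$. Suppose that
\begin{equation}\label{eq:admissible}
 \e^{c_0p_{j+1}}r_{j+1}\leq\e^{-c_0p_j}r_j,\qquad\sum_j\e^{-p_j}\leq\frac12,\qquad
 \sum_j\Bigl|\frac1{p_j}-\frac1{p_{j+1}}\Bigr|\leq\frac2{p_0}.
\end{equation}
Then there is a $1$-Lipschitz map $F:X\to\R^{n_0^2N_0}$ with $|F|\leq\e^{c_0p_1}r_1$ such that
\[
 |F(x)-F(x')|\geq c\,p_j^{-\gamma}|x-x'|
\]
whenever $|x-x'|$ lies in the window of $(r_j,p_j)$.
\end{proposition}
\begin{proof}
Put $R_j:=\e^{c_0p_j}r_j$. At each scale number the sets of Lemma~\ref{lem:step} from $1$ to $n_0^2$, and fix one such number $\alpha$. Start with $F_0=0$. Obtain $F_j$ from $F_{j-1}$ by that lemma with $(r_j,p_j)$. The first condition in \eqref{eq:admissible} gives $\Lip(DF_{j-1})\leq1/R_j$. The other two and Lemma~\ref{lem:potential}(i) show that the potential on $X$ never exceeds $4+4+2\log(2N_0+1)/p_0\leq9$. Hence $\norm{DF_j}\leq9$ on $X$, and every step is allowed.

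Let $x,x'\in X$ and $t:=|x-x'|$. Let $j$ be the last index with $R_j\geq t$. Between $x$ and $x'$ the map $F_{j-1}$ changes by at most $10t$, and $F_j-F_{j-1}$ by at most $42t$. The later steps contribute at most $2\sum_{i>j}R_i\leq4t$. If no such $j$ exists, the last bound covers all steps. So $F_J$ is $56$-Lipschitz on $X$.

The steps after step $j$ move each point by at most $2\e^{-c_0p_j}r_j$. So they preserve half of the lower bound in Lemma~\ref{lem:step}(iii). Take the direct sum of the maps $F_J$ over $\alpha$ and divide by $56n_0$.
\end{proof}

\subsection{General metric spaces}\label{sec:general}

Each estimate below is a family of closed conditions on pairs of points. After fixing the image of one point, Tychonoff's theorem therefore reduces it to finite subsets. A finite subset of a Hilbert space is isometric to a subset of some $H$.

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
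Apply the preceding results with $\lceil2s\rceil+1$ in place of $s$. Let $P\geq p_0$ be an integer that is large in terms of $M$ and $s$. For $j\in\Z$ put
\[
 p_j:=P+\lceil2\log(1+|j|)\rceil,\qquad a_0:=1,\qquad a_{j+1}:=\e^{-p_j}a_j,\qquad r_j:=\e^{-2p_j}a_j.
\]
The window of $(r_j,p_j)$ is $[a_{j+1},a_j]$, and these windows cover $(0,\infty)$. Since $|\log r_j|\leq(|j|+2)p_j$, we have $\lambda(r_j)\leq p_j$. By \eqref{eq:lambda}, $\lambda(t)\leq p_j^2$ whenever $|\log(t/r_j)|\leq p_j^2$. So $X$ is $p_j$-regular at scale $r_j$. For $t$ in the $j$th window we have $|\log t|\geq|j|-1$, and hence $p_j\leq(P+3)\lambda(t)$.

Put $B:=6c_0+4$. For $|i-j|\leq B$ we have $p_j/2\leq p_i\leq2p_j$. Hence $r_{j+B}\leq\e^{-3c_0p_j}r_j$. The sequence $(p_j)$ is monotone on each side of $0$, and $\sum_j\e^{-p_j}\leq3\e^{-P}$. So every finite run of indices in one residue class modulo $B$ satisfies \eqref{eq:admissible}. Apply Proposition~\ref{prop:finite} to each class, take the direct sum, and divide by $\sqrt B$.
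\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Under (i), the image of $X$ in Hilbert space is log-log homogeneous by Lemma~\ref{lem:invariance}. Composing with the map of Theorem~\ref{thm:quant} gives (ii). Under (ii), the same lemma shows that $X$ is log-log homogeneous, because $\R^N$ is doubling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Constants now depend only on $K$. By Remark~\ref{rem:doubling}, $X$ is $p$-regular at every scale with $s=\lceil\log_2K\rceil$. Let $L$ be at least a large constant $L_0$, and put $R_i:=\e^{iL}$ for $i\in\Z$. Cover $[R_{i-1},R_i]$ by at most $L$ consecutive windows with $p=p_0+\lceil\log L\rceil$. Split them into $2c_0$ residue classes and apply Proposition~\ref{prop:finite}. This gives $1$-Lipschitz maps $F_i:X\to\R^{N_1}$, with $N_1=N_1(K)$, such that
\[
 \diam F_i(X)\leq R_{i+1},\qquad|F_i(x)-F_i(x')|\geq|x-x'|/D\quad\text{if }R_{i-1}\leq|x-x'|\leq R_i,
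\]
where $D:=C(\log L)^\gamma$. Translate them to vanish at a common point. Below, $t=|x-x'|$ lies in $[R_{i-1},R_i]$.

(i) Replace $X$ by the given subset of at most $n$ points, and take $L:=\max\{L_0,\log n\}$. Compose each coordinate $g$ of $F_j$ with $v\mapsto\int_0^v\mathbf 1_{\R\setminus W}$, where $W$ is the $R_{j-3}$-neighborhood of $g(X)$. This shortens each increment of $g$ by at most $2nR_{j-3}\leq2R_{j-2}$. It makes $F_j(x)=F_j(x')$ for $j\geq i+3$. Sum the new maps over each residue class of $j$ modulo $3$, and take the direct sum of the three results. The terms with $j\leq i-3$ contribute at most $2R_{i-2}\leq2\e^{-L}t$. So the total increment lies between $t/(2D)$ and $6t$.

(ii) Take $L:=C'\varepsilon^{-1}\log\log(10/\varepsilon)$ and put $Q:=\e^{\varepsilon L}=(\log(10/\varepsilon))^{C'}$. For a large constant $C'$ we have $L\geq L_0$ and $Q\geq10D$. Sum the maps $R_j^{-\varepsilon}F_j$ over each residue class modulo $3$, and take the direct sum. In units of $R_i^{-\varepsilon}t$, the terms with $j\geq i+3$ contribute at most $2Q^{-3}$. Those with $j\leq i-3$ contribute at most $2Q^3\e^{-L}\leq2Q^{-2}$. So the total increment lies between $1/(2D)$ and $3Q^2$ units. Since $R_i^{-\varepsilon}t\leq t^{1-\varepsilon}\leq QR_i^{-\varepsilon}t$, the distortion is at most $Q^4$. This proves (ii) after enlarging $\gamma$.
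\end{proof}

\section{Necessity of the iterated logarithm}\label{sec:lower}

The crossing strips and the final packing argument in this section are those of \cite{OpenAI}. We make two changes to obtain a rate. We join the vertical strips of width $W$ by ramps, so that they disturb the squared horizontal derivative by only $O(W^{-2})$. We also replace the lexicographic maximum of that paper by an exponential potential. All constants in this section are absolute.

\begin{proposition}\label{prop:lower}
For every large integer $m$ there is a finite subset $X_m$ of the unit ball of $\ell_2$ with the following properties.
\begin{enumerate}
\item It has at most $\exp(\e^{3m^7})$ points, and its nonzero distances are at least $\exp(-\e^{3m^7})$.
\item Every subset of diameter $R$ is a union of $O(1)$ sets of diameter at most $R/2$.
\item For every $N$, each embedding of $X_m$ into $\R^N$ has distortion at least $m^{1/N}/5$.
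\end{enumerate}
\end{proposition}
\begin{proof}
Put $q:=m^7$, $\eta:=2^{-5q}$, $d_j:=\eta^{5j}$ and $L:=\lceil3\e^{2q}\rceil$. Let $v_1,\dots,v_m$ be the standard basis of $\R^m$. For $W\in\{2,4,\dots,2^{2q}\}$ define maps $h,g_W:\R\to\R^m$ by
\[
 h=v_i\ \text{ on }[i-1,i)+m\Z,\qquad g_W=v_i\ \text{ on }[(2i-2)W,(2i-1)W]+2mW\Z.
\]
Interpolate $g_W$ affinely on the remaining intervals.

We construct \emph{pieces} of generations $0,\dots,L$. A piece of generation $j$ is a flat rectangle with side lengths in $[d_j/2,2d_j]$ and with isometric coordinates $(x,y)$ based at a corner. Generation $0$ is a unit square centered at $0$. Each later generation uses a new copy of $\R^m$, orthogonal to everything before it.

Let $P$ be a piece of generation $j<L$. For each $W$ put $u_W:=\eta^3d_j/W^2$. Let $\Omega_W\subseteq P$ be the largest rectangle at the base corner that is tiled by \emph{periods} of size $2mWu_W\times mu_W$. It omits an $O(\eta)$ fraction of $P$. The two \emph{$W$-sheets} are the graphs over $\Omega_W$ of
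\[
 (x,y)\mapsto u_Wh(y/u_W)\qquad\text{and}\qquad(x,y)\mapsto u_Wg_W(x/u_W).
\]
Cut $\Omega_W$ into squares of side $d_{j+1}$. This is possible because $u_W/d_{j+1}$ is an integer, which is at least $1/\eta$. Shrink each square about its center by the factor $1-\eta$. The parts of the sheets above the shrunken squares are the \emph{children} of $P$. They inherit their coordinate directions from $P$, and coinciding children are identified. Let $X_m$ contain one point from each piece of generation $L$.

Distinct children of $P$ are at distance at least $\eta^2d_{j+1}$. For different $W$ this holds because the $W$-sheets have height between $u_W/\sqrt2$ and $u_W$ above $P$. For different squares it holds by projection. Over one square, two distinct children are at distance at least $\eta d_{j+1}/(2W)$. All descendants of $P$ lie within $2\eta^3d_j$ of $P$, and $P$ has at most $\eta^{-11}$ children. This gives (i). It also shows that each point of a sheet over $P$ is within $O(d_{j+1})$ of $X_m$.

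For (ii), let $P$ be the last common ancestor of a subset of diameter $R>0$, and let $j$ be its generation. Then $R\geq\eta^2d_{j+1}/2$. So the subset lies within $4\eta R$ of a set $\Sigma$ of diameter at most $2R$ contained in the sheets over $P$. The sheets with $u_W\leq R/100$ lie within $R/100$ of a plane. Comparing heights shows that $\Sigma$ meets only $O(1)$ of the other sheets, and it meets each of them in $O(1)$ flat strips. Covering these planar sets proves (ii).

For (iii), suppose that a $1$-Lipschitz map $f:X_m\to\R^N$ contracts distances by a factor at most $D<m^{1/N}/5$. Extend it to a $1$-Lipschitz map on $\ell_2$ by Kirszbraun's theorem. For a piece $P$ let $a_P,b_P\in\R^N$ be the means of $\partial_xf$ and $\partial_yf$ on $P$. Put
\[
 \Psi(P):=|a_P|^2+\varphi(|b_P|^2)\in[0,2],\qquad\varphi(t):=\e^{q(t-2)}.
\]
By the choice of $L$, there is a piece $P$ of generation less than $L$ whose children $P'$ all satisfy $\Psi(P')\leq\Psi(P)+\e^{-2q}$. Write $a=a_P$, $b=b_P$ and $\varphi_0:=\varphi(|b|^2)\in[\e^{-2q},\e^{-q}]$. Choose $W$ with
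\[
 m^{-8}/4\leq W^2\varphi_0\leq m^{-8},
\]
and rescale the source and the target so that $u_W=1$.

Let $f_1,f_2:\Omega_W\to\R^N$ be the values of $f$ on the graphs of $h$ and $g_W$. On each small square let $a_1,a_2,b_2$ be the means of $\partial_xf_1,\partial_xf_2,\partial_yf_2$. These are step functions on $\Omega_W$. Both $f_1$ and $f_2$ are within $1$ of $f|_P$, and the sides of $\Omega_W$ exceed $1/\eta$. Integration along lines therefore shows that their averages over $\Omega_W$ satisfy
\[
 \avg a_1=a+O(\eta),\qquad\avg a_2=a+O(\eta),\qquad\avg b_2=b+O(\eta).
\]
Shrinking a square changes these means by $O(\eta)$. The ramps multiply squared horizontal lengths by $1+2W^{-2}$. So the choice of $P$ gives the pointwise bounds
\[
 |a_1|^2\leq|a|^2+2\varphi_0+O(\eta),\qquad
 |a_2|^2+\varphi(|b_2|^2)\leq|a|^2+2\varphi_0+2W^{-2}+O(\eta).
\]
Averaging the first gives $\avg|a_1-a|^2\leq3\varphi_0$. Averaging the second and using Jensen's inequality gives $\varphi(\avg|b_2|^2)\leq11m^8\varphi_0$. Thus $\avg|b_2-b|^2=O(m^{-7}\log m)$. Consequently, on some period $\Pi$, the mean of $W|a_1-a|+|b_2-b|$ is $o(m^{-3})$ as $m\to\infty$.

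The area of $\Pi$ is $2m^2W$. For each $i\leq m$, Fubini's theorem gives $y_i$ with $h(y_i)=v_i$ and $x_i$ with $g_W(x_i)=v_i$ such that, integrating across $\Pi$,
\[
 \int|a_1(x,y_i)-a|\,dx=o(1/m),\qquad\int|b_2(x_i,y)-b|\,dy=o(1/m).
\]
The integral of $a_1$ across consecutive squares of a row is the increment of the vertical mean of $f_1$ in that row. So it differs from the increment of $f_1(\cdot,y_i)$ by $O(\eta)$. The same holds for $b_2$ and $f_2$. Hence $f_1-ax-by$ varies by $o(1/m)$ on the line $y=y_i$ in $\Pi$, and so does $f_2-ax-by$ on the line $x=x_i$. These two functions have a common value $z_i$ at $(x_i,y_i)$. For $i\neq l$ it follows that
\[
 z_i-z_l=f_1(x_l,y_i)-f_2(x_l,y_i)+o(1/m).
\]
The two source points on the right are at distance $\sqrt2$, and each is within $O(\eta)$ of $X_m$. Since $D<m$, we get $1/D\leq|z_i-z_l|\leq2$. Comparing volumes in $\R^N$ gives $m\leq(1+4D)^N\leq(5D)^N$, a contradiction.
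\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a unit vector $v\in\ell_2$. Let $X_*$ consist of $0$ and the copies $4^{-m}(3v+X_m)$ for all large $m$. This set is compact. The norms of the points of the $m$th copy lie between $2\cdot4^{-m}$ and $4\cdot4^{-m}$. So a subset of diameter $R$ meets only $O(1)$ copies outside $B(0,R/4)$. By Proposition~\ref{prop:lower}(ii), $X_*$ and all its subsets are doubling with one constant.

Every nonzero distance $t$ in the $m$th copy satisfies $t\leq2\cdot4^{-m}$ and $\lambda(t)\leq4m^7$. By Proposition~\ref{prop:lower}(iii), a $1$-Lipschitz map into $\R^N$ multiplies one such distance by at most $5m^{-1/N}\leq7\lambda(t)^{-1/(7N)}$. This proves (i).

For (ii) use the largest $m$ with $\e^{3m^7}\leq\log n$. For (iii) use the largest $m$ with $\e^{3m^7}\leq1/\varepsilon$. On that copy the identity map from the metric to its $(1-\varepsilon)$-snowflake has distortion at most $2\e$, so Proposition~\ref{prop:lower}(iii) applies again. If $n$ or $1/\varepsilon$ is bounded, both claims hold after decreasing $c$.
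\end{proof}

\end{document}
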